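# The Weyl problem in anti-de Sitter space with arbitrary data at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the isometric immersions into three-dimensional anti-de Sitter space of an arbitrary complete, simply connected surface $X$ of curvature $K<-1$. They are parametrized by the monotone maps $\partial X\to\mathbb{RP}^1$, continuous or not. We then show that, for two such surfaces, *every* orientation-preserving homeomorphism between their ideal boundaries is the gluing map of exactly one convex subset bounded by them. We assume neither quasi-symmetry nor any further bound on the curvature or its derivatives. The main new tool is a monotonicity principle for cross-ratios at infinity.

## 1. Introduction

Mess [Me] discovered that convex spacelike surfaces in the anti-de Sitter space $\mathrm{AdS}^{2,1}$ encode Thurston's earthquakes. His work led to a Lorentzian version of the Weyl problem: recover a convex subset from the metrics on its future and past boundaries. For closed surfaces, existence was proved by Diallo [Di] in curvature $-1$ and by Tamburelli [Ta] in curvature $<-1$.

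Without a cocompact group, one must also prescribe how the two boundaries meet at infinity. This datum is the *gluing map* of Bonsante, Danciger, Maloni and Schlenker [BDMS], who realized all quasi-symmetric gluing maps in constant curvature. Schlenker [S2] proposed the problem in variable curvature. The two results closest to ours are the following.

**Theorem 1.1** (Mesbah [M, Theorem 1.4]). *Let $h^\pm$ be complete conformal metrics on the disc with curvature in $(-1/\epsilon,-1-\epsilon)$, whose conformal factors have bounded hyperbolic derivatives of every order. Every normalized quasi-symmetric map is the gluing map of a convex subset which spans a quasi-circle and has boundary metrics $h^\pm$.*

**Theorem 1.2** (Prosanov–Schlenker–Smith [PSS]). *Two metrics of curvature $<-1$ on a closed surface are the boundary metrics of a unique marked anti-de Sitter spacetime with convex spacelike boundary.*

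Both theorems concern data that are uniform at infinity. The analogy with conformal welding suggests that some uniformity is needed, since a general circle homeomorphism may be the welding of no Jordan curve, or of many [Bi]. We show that in anti-de Sitter space none is needed.

An *admissible plane* is a smooth, oriented, complete, simply connected Riemannian surface $X$ with $K<-1$. Let $P:X\to\mathrm{AdS}^{2,1}$ be an isometric immersion, always taken smooth and positively oriented. Then $P$ is a past-convex or future-convex embedding, and every geodesic ray lands at infinity (Lemma 3.1). The landing map $\partial P$ has two components $\xi,\eta:\partial X\to\mathbb{RP}^1$, the *left* and *right boundary maps*.

**Definition 1.3.** Let $f:\partial X^+\to\partial X^-$ be an orientation-preserving homeomorphism. A *realization* of $(X^+,X^-,f)$ consists of a past-convex isometric immersion $P^+$ of $X^+$ and a future-convex one $P^-$ of $X^-$, with the same ideal boundary, such that $\partial P^+=\partial P^-\circ f$ outside a countable set.

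The region between the two surfaces is the convex subset in question. The exceptional set allows for lightlike segments in its ideal boundary. If there are none, the maps $\partial P^\pm$ are homeomorphisms and $f$ is the gluing map in the usual sense.

**Theorem A.** *Let $X^\pm$ be admissible planes and let $f:\partial X^+\to\partial X^-$ be any orientation-preserving homeomorphism. Then $(X^+,X^-,f)$ has a realization, unique up to an isometry of $\mathrm{AdS}^{2,1}$.*

The proof rests on a classification of single surfaces. A map of circles is *monotone* if it is injective and preserves cyclic order. It may have jumps, and we identify monotone maps that agree outside a countable set.

**Theorem B.** *Let $X$ be an admissible plane. The left boundary map is a bijection from the past-convex isometric immersions of $X$ into $\mathrm{AdS}^{2,1}=\mathrm{SL}(2,\mathbb R)$, modulo right translations, onto the monotone maps $\partial X\to\mathbb{RP}^1$.*

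Theorem B is the analogue, for an arbitrary metric of curvature $<-1$, of Thurston's earthquake theorem for all circle homeomorphisms [Th]. Its cocompact case is due to Tamburelli [Ta] for existence and to Chen and Schlenker [CS] for uniqueness. In constant curvature it is closely related to the extension theorem of Bonsante and Seppi [BS1].

**Corollary 1.4.**

1. *If a group acts on $X^\pm$ by orientation-preserving isometries and $f$ is equivariant, then the realization is equivariant. In particular, Theorem A contains Theorem 1.2.*
2. *Every admissible plane has an isometric embedding asymptotic to a totally geodesic spacelike plane, unique up to isometry.*

Theorem B makes $\eta$ a function of $\xi$, up to Möbius maps. The key to uniqueness in Theorem A is that this function is monotone: raising $\xi$ away from two arcs strictly increases the cross-ratio of their images under $\eta$ (Theorem 6.1). For future-convex surfaces the inequality is reversed. No modulus of continuity enters.

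Several ingredients have earlier sources. Formula (3.3) is a frame version of a formula of Krasnov and Schlenker [KS]. The inequalities (3.4) are modelled on Thurston's proof of the earthquake theorem. The comparison surface of Section 4 is a relative of the rotation diagram of classical bending theory. Proposition 7.2 is a local form of the degeneration to a rhombus used in [BDMS, M]. We do not treat pleated or non-smooth surfaces.

### Outline of the paper

Section 2 fixes notation, and Section 3 constructs the boundary maps. Section 4 proves uniqueness and compactness for one surface. Section 5 deduces Theorem B by approximation. Section 6 proves the monotonicity principle, Section 7 contains two estimates for gluing maps, and Section 8 proves Theorem A.

## 2. Preliminaries

### 2.1. Admissible planes

We work on the universal cover of the unit tangent bundle of $X$. We write $v+\theta$ for the rotation of $v$ by $\theta$, and $v_t$ for the geodesic flow. The visual angle at a base point identifies the universal cover of $\partial X$ with $\mathbb R$, and $v^+\in\mathbb R$ is the lifted forward endpoint of $v$. If $\zeta<\zeta'<\zeta+2\pi$, some $v$ satisfies $v^+=\zeta$ and $(v+\pi)^+=\zeta'$.

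We write $X_n\to X$ for pointed smooth convergence of admissible planes. Since $K<-1$, the maps $v\mapsto v^+$ then converge locally uniformly.

### 2.2. Monotone maps

We lift monotone maps to strictly increasing maps of $\mathbb R$ commuting with translation by $2\pi$. Convergence means convergence at the continuity points of the limit. Put
$$J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad S=JH,\quad k_\theta=e^{\theta J/2}.$$
The universal cover $G$ of $\mathrm{SL}(2,\mathbb R)$ acts on $\mathbb R$, where $\theta$ represents the ray through $(\cos\frac\theta2,\sin\frac\theta2)$. We use the same letter for an element of $G$ and its matrix.

If $g_n$ diverges in $G$ and $g_n(0)$ is bounded, a subsequence converges on some interval $(e,e+2\pi)$ to a constant. Consequently, if $\xi_n$ and $g_n\xi_n$ both converge to strictly increasing maps, then $g_n$ converges.

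### 2.3. Cross-ratio

Let $\mathcal L=d\alpha\,d\beta/(4\sin^2\frac{\alpha-\beta}2)$ be the Liouville measure. Let $U,V$ be arcs with disjoint closures, and let $U^*,V^*$ be the two complementary arcs. If $d$ is the distance between the geodesics of $\mathbb H^2$ spanning $U$ and $V$, then
$$\mathcal L(U\times V)=2\log\coth(d/2),\qquad e^{-\mathcal L(U\times V)}+e^{-\mathcal L(U^*\times V^*)}=1.\tag{2.1}$$
For a monotone map $\eta$, put $\mathcal L_\eta(U\times V)=\mathcal L(\hat U\times\hat V)$, where $\hat U=\bigcup_{\zeta\in U}[\eta(\zeta-),\eta(\zeta+)]$.

## 3. Anti-de Sitter space

### 3.1. The Lie group model

We give $M_2(\mathbb R)$ the form $\langle M,M\rangle=-\det M$ and take $\mathrm{AdS}^{2,1}=\mathrm{SL}(2,\mathbb R)$. The hyperbolic plane $\mathbb H^2$ is the conjugacy class of $J$. Ideal points are the null rays spanned by
$$q(a,b)=k_a(J-S)k_b^{-1}=\cos\tfrac{a-b}2\,J-\sin\tfrac{a-b}2\cdot 1-\cos\tfrac{a+b}2\,S+\sin\tfrac{a+b}2\,H.\tag{3.1}$$
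The isometry $M\mapsto gMh^{-1}$ sends the ray of $q(a,b)$ to that of $q(ga,hb)$. Moreover
$$\langle q(a,b),q(a',b')\rangle=-2\sin\tfrac{a-a'}2\sin\tfrac{b-b'}2.\tag{3.2}$$

We use one standard fact [BS2, Section 4]. In the conformal model, a connected, properly immersed spacelike surface is the graph of a $1$-Lipschitz function on a hemisphere. No two of its points lie on a timelike geodesic, and its ideal boundary is the graph of the extension to the equator.

### 3.2. The left and right frames

A unit vector $v\in T_xX$ identifies $T_xX$ with $\mathrm{span}(H,S)$, by $v\mapsto H$ and $v+\frac\pi2\mapsto S$. Left multiplication by $J$ is then the complex structure.

Let $P$ be an isometric immersion with future unit normal $N$. We fix the orientations by requiring that there be continuous frames $g_l(v),g_r(v)\in G$ with
$$P=g_lJg_r^{-1},\qquad N=g_lg_r^{-1},\qquad dP(w)=g_l\,wJ\,g_r^{-1}.$$
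They satisfy $g_{l,r}(v+\theta)=g_{l,r}(v)k_\theta$.

Define $B$ by $dN=-dP\circ B$. The Gauss equation reads $\det B=-1-K>0$. Thus $P$ is *past-convex* ($B>0$) or *future-convex* ($B<0$). Differentiating $P$ and $N$ gives
$$g_l^{-1}dg_l=\tfrac12\omega J+\tfrac12(\mathrm{Id}+JB)w,\qquad g_r^{-1}dg_r=\tfrac12\omega J+\tfrac12(\mathrm{Id}-JB)w,\tag{3.3}$$
where $\omega$ is the connection form and $w$ is the velocity of the base point. We set
$$\Phi_{l,r}(v)=g_{l,r}(v)\cdot0\in\mathbb R,\qquad \Pi_{l,r}=g_{l,r}Jg_{l,r}^{-1}\in\mathbb H^2.$$

Two isometries exchange past and future convexity. The map $\tau(M)=-M^{-1}$ swaps the two frames. The map $\sigma(M)=-HMH$, combined with reversal of the orientation of $X$, changes the sign of all angles. It therefore suffices to study past-convex immersions.

### 3.3. The boundary maps

**Lemma 3.1.** *Let $P$ be a past-convex isometric immersion of an admissible plane.*

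1. *We have $-\langle P(x),P(y)\rangle\ge\cosh d(x,y)$. In particular $P$ is a proper embedding.*
2. *There are monotone maps $\xi$, left-continuous, and $\eta$, right-continuous, such that the image of every ray ending at $\zeta$ converges to $q(\xi(\zeta),\eta(\zeta))$. For all $v$ and $\zeta$,*
$$\Phi_l(v)<\xi(v^+)<\Phi_l(v+\pi),\qquad \Phi_r(v-\pi)<\eta(v^+)<\Phi_r(v),\tag{3.4}$$
$$0\le g_l(v)^{-1}\xi(\zeta)-g_r(v)^{-1}\eta(\zeta)<\pi.\tag{3.5}$$
3. *The weak form of (3.4), for $v^+$ in a dense set, determines $\xi$ and $\eta$ among nondecreasing maps, outside a countable set.*

*Proof.* Along a geodesic put $\kappa=\langle Bv_t,v_t\rangle>0$. In (3.3) the coefficient of $S$ is $\pm\kappa/2$, and $\omega=0$. Hence the intervals
$$[\Phi_l(v_t),\Phi_l(v_t+\pi)],\qquad[\Phi_r(v_t-\pi),\Phi_r(v_t)]\tag{3.6}$$
shrink strictly at both ends as $t$ increases. Let $\xi_v=\lim\Phi_l(v_t)$ and $\eta_v=\lim\Phi_r(v_t)$.

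The vector $n=P+\dot P$ spans the ray $q(\Phi_l(v_t),\Phi_r(v_t))$. By (3.1) and (3.6), $\langle n(t),N(0)\rangle\ge0$ for $t\geq0$. Since
$$P(t)=e^{-t}P(0)+\int_0^te^{t'-t}n(t')\,dt',$$
we get $\langle P(y),N(x)\rangle\ge0$ for all $x,y$. Also $\ddot P=P-\kappa N$. So if $Y$ lies in $P(X)$ or spans a ray of its ideal boundary, the function $u=-\langle P,Y\rangle$ satisfies $\ddot u\ge u$ along geodesics. Taking $Y=P(x)$ proves (1). The integral formula then shows that $P(t)$ converges to the ray $q(\xi_v,\eta_v)$.

Fix $v$ and take $Y=q(\xi_v,\eta_v)$, so that $u$ is nonnegative and convex. For another unit vector $v'$ put $a=g_l(v')^{-1}\xi_v$ and $b=g_r(v')^{-1}\eta_v$. Up to a common positive factor, (3.1) gives
$$u=\cos\tfrac{a-b}2,\qquad \langle N,Y\rangle=\sin\tfrac{a-b}2,\qquad du(v')=-\cos\tfrac{a+b}2 .$$
Thus $du$ never vanishes, and $u>0$. At $v'=v$ we have $-\pi<b<0<a<\pi$. By continuity, $0\le a-b<\pi$ for all $v'$.

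The same formulas show that $u$ decreases along the ray of $v$. By convexity it is bounded on every asymptotic ray. On such a ray, $\ddot u\ge u$ forces $u+\dot u\le0$, that is, $\cos\frac{a-b}2\le\cos\frac{a+b}2$. The set $\{v':v'^+=v^+\}$ is connected, so $b\le0\le a$ on it. Flowing $v'$ forward gives $\xi_{v'}\le\xi_v$ and $\eta_{v'}\ge\eta_v$. By symmetry these are equalities. Therefore
$$\xi(\zeta)=\sup_{v^+=\zeta}\Phi_l(v),\qquad\eta(\zeta)=\inf_{v^+=\zeta}\Phi_r(v)$$
satisfy (3.4) and (3.5). They are a supremum and an infimum of continuous increasing functions, which gives the one-sided continuity.

Finally, if $v^+=\zeta$ and $(v+\pi)^+=\zeta'$, then $\xi(\zeta)<\Phi_l(v+\pi)<\xi(\zeta')$ and $\eta(\zeta)<\Phi_r(v)<\eta(\zeta')$. This proves strict monotonicity. Applied to two candidate maps, it proves (3). ∎

In a realization we identify the two ideal circles by $f$. We lift the frames so that $P^+$ and $P^-$ have the same maps $\xi,\eta$ outside a countable set.

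**Lemma 3.2.** *In a realization, $\xi$ and $\eta$ have no common jump.*

*Proof.* The rays to $\zeta$ land at $q(\xi(\zeta-),\eta(\zeta+))$ for $P^+$, and at $q(\xi(\zeta+),\eta(\zeta-))$ for $P^-$. Both lie in the ideal boundary of $P^+$, so their product is nonpositive by Lemma 3.1(1). At a common jump it would be positive by (3.2). ∎

## 4. Convex surfaces with a prescribed left boundary map

### 4.1. Uniqueness

Let $P,P'$ be past-convex isometric immersions of the same plane $X$. Primes refer to $P'$. Put
$$\bar B=\tfrac12(B+B'),\quad D=\mathrm{Id}+J\bar B,\quad m=g_l'k_\pi g_l^{-1},\quad s=\langle m,1\rangle=-\tfrac12\operatorname{tr}m .$$
The *comparison surface* $m$ is a function on $X$, and
$$m(\Phi_l(v))=\Phi_l'(v+\pi),\qquad dm(w)=-g_l'(JDw)g_l^{-1}.\tag{4.1}$$

**Lemma 4.1.** *The map $m$ is a spacelike immersion. Let $I_m$ be its induced metric. For every linear form $\ell$ on $M_2(\mathbb R)$, the function $u=\ell\circ m$ satisfies the elliptic equation*
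$$(\bar B^{-1})^{ij}\big(\operatorname{Hess}_{I_m}u-u\,I_m\big)_{ij}=0.$$
*In particular $u$ has no positive local maximum. If $u\ge0$, then either $u>0$ or $u\equiv0$.*

*Proof.* We have $\det D=1+\det\bar B>0$, so $m$ is a spacelike immersion with unit normal $g_l'g_l^{-1}$. By (3.3), its second fundamental form is a constant multiple of $\langle D\,\cdot,(B'-B)\,\cdot\rangle$. The contraction of this form with $\bar B^{-1}$ is
$$\operatorname{tr}\big((B'-B)\bar B^{-1}\big)+\operatorname{tr}\big((B'-B)J\big)=\frac{\det B'-\det B}{\det\bar B}=0.$$
The Gauss formula gives the equation. The last assertions are the maximum principle. ∎

**Proposition 4.2.**

1. *If $\xi=\xi'$, then $g_l=g_l'$, and $P'$ is a right translate of $P$.*
2. *If $\xi\le\xi'$ are continuous and agree on an arc, then $s\ge0$, and $m(x)$ tends to the ray $q(\xi'(\zeta),\xi(\zeta))$ as $x\to\zeta\in\partial X$.*

*Proof.* We first study $m$ at infinity. Fix $\zeta$ and write $\xi_\pm=\xi(\zeta\pm)$. Given $\epsilon>0$, consider a geodesic from $\zeta'$ to $\zeta$, with $\zeta'>\zeta$ close to $\zeta$. A tangent vector $v$ far along it satisfies
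$$\Phi_l(v)>\xi_--\epsilon,\qquad \Phi_l(v+\pi)<\xi_++\epsilon,$$
and likewise for $P'$. Join its base point to any $x$ near $\zeta$. By (3.6), the final tangent vector of this segment satisfies the same inequalities. On the other hand, the vector $v'$ at $x$ pointing to $\zeta$ satisfies $\Phi_l(v')\le\xi_-$ and $\Phi_l(v'+\pi)\ge\xi_+$, and likewise for $P'$. So by (4.1), for $x$ near $\zeta$,
$$\begin{aligned}m(\xi_--\epsilon)&\le\xi'_++\epsilon,& m(\xi_-)&\ge\xi_+',\\ m(\xi_++\epsilon)&\ge\xi'_-+2\pi-\epsilon,\qquad& m(\xi_+)&\le\xi_-'+2\pi.\end{aligned}\tag{4.2}$$

In case (2) this gives the stated limit. Since $0\le\xi'-\xi<2\pi$, formula (3.1) yields $\liminf s/\|m\|\ge0$ at infinity, for any matrix norm.

In case (1), (3.4) and (4.1) give $\theta<m(\theta)<\theta+2\pi$ for all $\theta$. Thus $m$ is elliptic and $|s|<1$. By (4.2), any finite limit of $m$ at $\zeta$ exchanges two distinct points $\xi_\pm$ of the circle, so it has trace zero.

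Now choose three distinct points of the circle at which $\xi$ and $\xi'$ agree, with values $\theta_1,\theta_2,\theta_3$. By (3.4) and (4.1), $\theta_i<m(\theta_i)<\theta_i+2\pi$. Hence
$$-\langle m,q(\theta_i,\theta_i)\rangle>0.\tag{4.3}$$
Let $\ell(m)$ be the sum of these three terms. By (3.2), no null ray annihilates all three. So $\ell(m)\ge c\|m\|$ for some $c>0$ when $\|m\|$ is large.

In both cases, $-s-\epsilon\ell(m)$ has nonpositive upper limit at infinity for every $\epsilon>0$. By Lemma 4.1 it is nonpositive. Hence $s\ge0$.

In case (1), exchanging $P$ and $P'$ changes the sign of $s$, so $s\equiv0$. Then $m$ lies in the plane $1^\perp$, and its normal $g_l'g_l^{-1}$ is central in $G$. By (3.4) it is trivial. Now (3.3) gives $B=B'$, so $g_r'g_r^{-1}$ is constant. ∎

Take $P'=P$ in (2). We see that $\Pi_l$ extends continuously by $\xi$ whenever $\xi$ is continuous. By symmetry the same holds for $\Pi_r$ and $\eta$.

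### 4.2. Compactness

We use the following theorem of Schlenker [S1, Theorem 5.5]. Consider spacelike immersions of a disc in $\mathrm{AdS}^{2,1}$ whose metrics converge smoothly, with $\det B$ between two positive constants. If their $1$-jets converge at a point and the integrals of their mean curvatures are bounded, then a subsequence converges smoothly.

In this subsection $X_n\to X$, and $P_n$ is a past-convex isometric immersion of $X_n$.

**Lemma 4.3.** *Suppose that $\xi_n$ converges to a nondecreasing map $\xi$, that $v_n\to v$, and that $g_{l,n}(v_n)$ diverges. After extraction, there are $e,c$ such that $\Phi_{l,n}(v_n+\theta)\to c$ for $\theta\in(e,e+2\pi)$, and $\xi((v+\theta)^+)=c$ for $\theta\in(e,e+\pi)$. The corresponding points $\Pi_{l,n}$ tend to the ideal point $c$. The same holds on the right, with the half-circle $(e+\pi,e+2\pi)$.*

*Proof.* By (3.4), $\Phi_{l,n}(v_n)$ is bounded. Apply Section 2.2 and pass to the limit in (3.4). ∎

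**Proposition 4.4.** *If $\xi_n$ converges to a monotone map $\xi$, then right translates of $P_n$ converge smoothly to an isometric immersion $P$ with left boundary map $\xi$. Their right boundary maps converge to that of $P$.*

*Proof.* The map $\xi$ is constant on no arc, so the left frames are locally bounded by Lemma 4.3. Normalize $P_n=1$ at the base point. Since $dP(w)P^{-1}=g_lwg_l^{-1}$, the $1$-jets of $P_n$ are locally bounded.

The equation $\Delta P=2P-(\operatorname{tr}B)N$ gives
$$\operatorname{div}(dP\,P^{-1})=(\operatorname{tr}B)\,\Pi_l.$$
Pair this with $J$ and integrate over a disc. As $\langle\Pi_l,J\rangle\le-1$, the integrals of $\operatorname{tr}B_n$ are bounded. Schlenker's theorem gives a smoothly convergent subsequence. Lemma 3.1(3) identifies the boundary maps of the limit. By Proposition 4.2(1), the limit does not depend on the subsequence. ∎

## 5. Approximation

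Call an admissible plane *tame* if its curvature is constant outside a compact set. Call $(X,\xi)$ tame if, moreover, $\xi$ is quasi-symmetric in the visual angle.

In polar coordinates a tame metric is $dr^2+j^2d\theta^2$, with $j=a(\theta)e^{\lambda r}+b(\theta)e^{-\lambda r}$ and $a>0$ for large $r$. These coordinates, with $r$ rescaled, give a bi-Lipschitz map to $\mathbb H^2$. So a tame $\xi$ is the boundary map of a quasi-isometry.

A tame plane is also conformally a disc. Its conformal factor and all its hyperbolic derivatives are bounded, by the Ahlfors–Schwarz lemma and elliptic regularity (see [M, Lemma 6.4]). Thus Theorem 1.1 applies to tame planes.

Every admissible plane $X$ is a limit of tame planes $X_n$. To see this, interpolate its curvature to $-2$ on $n\le r\le n+1$ and solve $j''+K_nj=0$. Every monotone map is a limit of its piecewise linear interpolations, which are quasi-symmetric.

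*Proof of Theorem B.* By Lemma 3.1 and Proposition 4.2, only existence remains. By Proposition 4.4, we may assume that $(X,\xi)$ is tame. Identify $X$ conformally with the disc and normalize $\xi$. We use three known results.

- A normalized quasi-symmetric map is a uniform limit of homeomorphisms $\xi_n$ conjugating cocompact Fuchsian representations $\rho_n$ to $\rho_n'$, with injectivity radii tending to infinity [BDMS, Proposition 9.1].
- The metric of $X$ is a smooth limit of $\rho_n$-invariant conformal metrics with curvature in a fixed compact subset of $(-\infty,-1)$ [M, Proposition 6.1].
- A metric of curvature $<-1$ on a closed surface has an equivariant past-convex isometric immersion with any prescribed Fuchsian left holonomy [Ta].

We obtain immersions $P_n$ with left holonomy $\rho_n'$. Their left boundary maps are monotone and equivariant, hence equal to $\xi_n$. The metrics are uniformly bi-Lipschitz to the hyperbolic metric, so by the Morse lemma $\xi_n\to\xi$ in visual coordinates as well. Proposition 4.4 concludes the proof. ∎

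**Lemma 5.1.** *Let $(X,\xi)$ and $(X,\xi')$ be tame, with immersions $P,P'$.*

1. *The operators $B$ and $B^{-1}$ are bounded, $\Pi_r$ is a diffeomorphism onto $\mathbb H^2$, and $\eta$ is a homeomorphism.*
2. *Suppose that $\xi=\xi'$ near $\zeta$, and put $h=\eta'\circ\eta^{-1}$. As $x\to\zeta$, the frames at $x$ satisfy $g_l^{-1}g_l'\to1$, and $g_r'^{-1}hg_r\to\mathrm{id}$ uniformly.*

*Proof.* (1) Let $x_n$ be any sequence in $X$. The pointed planes $(X,x_n)$ subconverge. Extend $\xi$ to a quasi-isometry, and compose with isometries so that the image of $x_n$ is fixed. In visual coordinates at $x_n$, the boundary maps then subconverge to a homeomorphism. By Proposition 4.4, the immersions based at $x_n$ subconverge up to isometry. Hence $B$ is bounded. So is $B^{-1}$, by the Gauss equation.

By (3.3), $\Pi_r$ is uniformly locally bi-Lipschitz, hence a diffeomorphism. Suppose $\eta$ jumps at some point. Applying (3.4) to the vectors pointing there shows that $\Pi_r$ misses the open half-plane over the jump. This is impossible.

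(2) Let $x_n\to\zeta$, and normalize each immersion by its own frames at $x_n$. After extraction they converge to immersions $P_\infty,P_\infty'$ of one plane, with bounded shape operators. As in (1), their right boundary maps are homeomorphisms.

Seen from $x_n$, the set where $\xi\ne\xi'$ shrinks to one direction. So $g_l^{-1}g_l'$ converges to some $A\in G$ with $A\xi_\infty'=\xi_\infty$. Proposition 4.2(1) gives $Ag'_{l,\infty}=g_{l,\infty}$. Hence $A=1$ and $P_\infty=P_\infty'$. The two normalized right boundary maps therefore converge uniformly to the same homeomorphism. ∎

## 6. Monotonicity of cross-ratios

**Theorem 6.1.** *Let $P,P'$ be past-convex isometric immersions of an admissible plane. Let $U=(a,b]$ and $V=(c,d]$ be arcs with disjoint closures. If $\xi\le\xi'$, with equality on $U\cup V$, then*
$$\mathcal L_\eta(U\times V)\le\mathcal L_{\eta'}(U\times V).$$
*The inequality is strict unless $\xi=\xi'$.*

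The proof constructs a contraction between the right hyperbolic planes of $P$ and $P'$.

### 6.1. A pointwise identity

Assume that $s\ge0$ and that $\xi=\xi'$ on an arc. On the open set $Z=\{s<1\}$, write
$$m=\cos\phi+\sin\phi\;Q,\qquad \cos\phi=-s,\qquad \phi\in[\tfrac\pi2,\pi).$$
By (4.3), $Q\in\mathbb H^2$, and $m$ is the rotation about $Q$ through the angle $2\phi$. Also by (4.3), $m$ never equals $-1$. So $Q$ tends to infinity at every point of $\partial Z\cap X$. Define maps $Z\to\mathbb H^2$ by
$$\Theta=P^{-1}QP,\qquad\Theta'=P'^{-1}QP'.$$

**Lemma 6.2.** *Let $\rho$ be the distance from $Q$ to $\Pi_l$. For every unit vector $w$ tangent to $Z$,*
$$|d\Theta(w)|^2-|d\Theta'(w)|^2=\frac{8s\cosh\rho}{\sqrt{1-s^2}}\,\langle\bar Bw,w\rangle,\qquad |d\Theta(w)|\ge\langle\bar Bw,w\rangle.$$

*Proof.* All differentials are evaluated on $w$. Put $T=dP\,P^{-1}=g_lwg_l^{-1}$. Then $dP'\,P'^{-1}=-mTm^{-1}$. The matrix $W=\frac12[Q,T]$ anticommutes with $Q$, so $mWm^{-1}=m^2W$. Therefore
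$$P\,d\Theta\,P^{-1}=dQ+2W,\qquad P'\,d\Theta'\,P'^{-1}=dQ-2m^2W.$$
Since $1+m^2=2\cos\phi\;m$, we obtain
$$|d\Theta|^2-|d\Theta'|^2=-8s\,\langle dQ,mW\rangle.$$

We compute the last product. The vector $mW$ is orthogonal to $1$ and $Q$, and it differs from $QmT$ by a multiple of $m$. Also $\sin\phi\;Qm=\cos\phi\;m-1$. Hence
$$\sin^2\phi\,\langle dQ,mW\rangle=\sin\phi\,\langle dm,QmT\rangle=-s\langle dm,mT\rangle-\langle dm,T\rangle.$$
Write $g_l^{-1}g_l'=c_0+sJ+\beta$ with $\beta\in\mathrm{span}(H,S)$. From $g_l'g_l^{-1}=-m\Pi_l$ we get $c_0=\sin\phi\cosh\rho$. Formula (4.1) gives
$$\langle dm,mT\rangle=-\langle Dw,w\rangle,\qquad \langle dm,T\rangle=c_0\langle\bar Bw,w\rangle+s\langle Dw,w\rangle.$$
Thus $\langle dQ,mW\rangle=-\cosh\rho\,\langle\bar Bw,w\rangle/\sin\phi$, which proves the identity.

Next, $\langle W,mW\rangle=-s|W|^2\le0$, so
$$\langle dQ+2W,mW\rangle\le-\cosh\rho\,\langle\bar Bw,w\rangle.$$
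Since $T$ is a unit vector orthogonal to $\Pi_l$, we have $|mW|^2=1+\langle T,Q\rangle^2\le\cosh^2\rho$. The Cauchy–Schwarz inequality in $T_Q\mathbb H^2$ gives the lower bound. ∎

### 6.2. The tame case

**Lemma 6.3.** *Let $(X,\xi)$ and $(X,\xi')$ be tame, with $\xi\le\xi'$ and equality on a nonempty open set $O$. Then $\Theta:Z\to\mathbb H^2$ is a diffeomorphism, and $F=\Theta'\circ\Theta^{-1}$ is $1$-Lipschitz. For $h=\eta'\circ\eta^{-1}$, we have on $\eta(O)\times\eta(O)$, off the diagonal,*
$$h^*\mathcal L\ge e^{\delta}\mathcal L,\qquad \delta(\alpha,\beta)=\int_\gamma\big(1-|dF(\dot\gamma)|\big),$$
*where $\gamma$ is the unit speed geodesic from $\alpha$ to $\beta$.*

*Proof.* By Proposition 4.2(2), $s\ge0$ and $m$ is proper. So $m(X)$ meets each timelike geodesic $\phi\mapsto e^{\phi Q}$ transversally and at most once. Hence $Q:Z\to\mathbb H^2$ is an injective, proper local diffeomorphism. The set $Z$ is nonempty by Lemma 5.1(2), and therefore it is connected.

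A path leaving every compact subset of $Z$ either has infinite length in $X$ or converges to a point of $\partial Z\cap X$. In the first case its image under $\Theta$ has infinite length, by Lemmas 6.2 and 5.1(1). In the second case its image is unbounded. So $\Theta$ pulls back the hyperbolic metric to a complete metric, and is a diffeomorphism. By Lemma 6.2, $F$ is $1$-Lipschitz.

Fix distinct $\alpha,\beta\in\eta(O)$. Let $U_t\ni\alpha$ and $V_t\ni\beta$ be the arcs cut off by the perpendiculars to $\gamma$ at $\gamma(-t)$ and $\gamma(t)$. Put $x=\Pi_r^{-1}(\gamma(-t))$. As $t\to\infty$, the point $x$ tends to $\eta^{-1}(\alpha)\in O$.

By Lemma 5.1(2), $Q(x)$ is within $o(1)$ of both $\Pi_l(x)$ and $\Pi_l'(x)$. So $\Theta(x)$ and $\Theta'(x)$ are within $o(1)$ of $\Pi_r(x)$ and $\Pi_r'(x)$ respectively. By the same lemma, the geodesic spanning $h(U_t)$ passes within $o(1)$ of $\Pi_r'(x)$, hence of $F(\gamma(-t))$. The same holds at $\beta$.

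The geodesics spanning $h(U_t)$ and $h(V_t)$ are therefore at distance at most
$$2t-\int_{-t}^t\big(1-|dF(\dot\gamma)|\big)+o(1).$$
By (2.1),
$$\liminf_{t\to\infty}\frac{\mathcal L(hU_t\times hV_t)}{\mathcal L(U_t\times V_t)}\ge e^{\delta(\alpha,\beta)}.$$
These rectangles shrink to $(\alpha,\beta)$ with bounded eccentricity. The Lebesgue differentiation theorem gives the inequality of measures. ∎

### 6.3. Proof of Theorem 6.1

If $\xi=\xi'$, apply Proposition 4.2(1). Assume $\xi\ne\xi'$.

*Approximation.* Take tame planes $X_n\to X$ and piecewise linear interpolations $\xi_n\to\xi$. By Theorem B and Proposition 4.4, the corresponding immersions can be chosen with $P_n\to P$ and $\eta_n\to\eta$. Choose interpolation nodes $b_n>b$ and $d_n>d$, tending to $b$ and $d$ so slowly that
$$\eta_n(b_n)\to\eta(b+),\qquad\eta_n(d_n)\to\eta(d+).$$
Let $\xi_n'$ interpolate, at the same nodes, the monotone map equal to $\xi$ on $(a,b_n]\cup(c,d_n]$ and to $\xi'$ elsewhere. Then $\xi_n\le\xi_n'$ and $\xi_n'\to\xi'$. We may thus assume $P_n'\to P'$ and $\eta_n'\to\eta'$.

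Lemma 6.3 applies to each pair $P_n,P'_n$. In particular $s=\lim s_n\ge0$. If $s$ vanished identically, the left frames would agree and we would have $\xi=\xi'$. So $s>0$ by Lemma 4.1.

*A uniform contraction.* Choose continuity points $\zeta_1<\zeta_2<\zeta_3$ inside $U$ and $\zeta_4<\zeta_5<\zeta_6$ inside $V$. Choose $z$ on the geodesic from $\eta(\zeta_2)$ to $\eta(\zeta_5)$, strictly between the geodesics $\eta(\zeta_1)\eta(\zeta_3)$ and $\eta(\zeta_4)\eta(\zeta_6)$. Then $z$ is interior to the convex hull of any five of the points $\eta(\zeta_i)$. We claim that $x_n=\Theta_n^{-1}(z)$ has a limit point in $Z$.

Regard $P_n(x_n)$ as the element $g_{l,n}k_\pi g_{r,n}^{-1}$ of $G$. At $x_n$, formulas (3.4), (3.5) and (4.1) give
$$\xi_n(\zeta_i)<P_n\,\eta_n(\zeta_i)<m_n^{-1}\big(\xi_n(\zeta_i)+2\pi\big).$$
Seen from $Q_n=Q_n(x_n)$, the two outer points are separated by the angle $2\pi-2\phi_n\le\pi$. Also $P_n(x_n)$ sends $z$ to $Q_n$.

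Suppose that $Q_n$ tends to infinity along a subsequence. Then five of the points $\xi_n(\zeta_i)$ lie within a visual angle $o(1)$ at $Q_n$. So the five corresponding points $\eta_n(\zeta_i)$ lie in an arc of visual angle at most $\pi+o(1)$ at $z$. This contradicts the choice of $z$.

Thus $Q_n$ is bounded, and so is $P_n(x_n)$. By Lemma 3.1(1), $x_n$ is bounded. After extraction it converges to a point $x$, which lies in $Z$ because $Q_n$ is bounded and $m(x)\ne-1$. This proves the claim.

Near $x$ the maps $\Theta_n,\Theta_n'$ converge smoothly. By Lemma 6.2 and $s(x)>0$, there is $\epsilon>0$ such that $|dF_n|\le1-\epsilon$ on a fixed ball about $z$, for large $n$. So $\delta_n$ has a uniform positive lower bound near $(\eta(\zeta_2),\eta(\zeta_5))$.

*The limit.* Let $a'\in(a,\zeta_1)$ and $c'\in(c,\zeta_4)$ be continuity points of $\eta$ and $\eta'$. By Lemma 6.3 there is $\epsilon_0>0$, independent of $a'$ and $c'$, such that for large $n$
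$$\mathcal L_{\eta_n'}\big((a',b_n)\times(c',d_n)\big)\ge\mathcal L_{\eta_n}\big((a',b_n)\times(c',d_n)\big)+\epsilon_0.$$
Monotonicity gives $\limsup\eta_n'(b_n)\le\eta'(b+)$, and similarly at $d$. Let $n\to\infty$, and then let $a'\downarrow a$ and $c'\downarrow c$. ∎

## 7. Gluing maps

### 7.1. Maps with finitely many crossings

**Proposition 7.1.** *Let $E_1,\dots,E_k$, with $k\ge2$, be arcs $E_j=(a_j,b_j]$ with disjoint closures. Put $E_*=E_2\cup\dots\cup E_k$. Suppose that $\xi'\ge\xi$ on $E_1\cup E_*$, that $\xi'\le\xi$ elsewhere, and that each inequality is strict somewhere. Then the past-convex immersions with these left boundary maps satisfy*
$$\mathcal L_{\eta'}(E_1\times E_*)<\mathcal L_\eta(E_1\times E_*).$$
*For future-convex immersions the reverse inequality holds, with the arcs $[a_j,b_j)$.*

*Proof.* Let $\xi_1$ equal $\xi'$ on $E_1$ and $\xi$ elsewhere, and let $\xi_2=\max(\xi,\xi')$. Both are monotone, so Theorem B provides the corresponding immersions. We follow the right Liouville measure through three steps.

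From $\xi$ to $\xi_1$, the two arcs complementary to $E_1\cup E_j$ are unchanged, for each $j\geq2$. By Theorem 6.1 and (2.1), the measure of $E_1\times E_j$ does not increase.

From $\xi_1$ to $\xi_2$, let $V$ be the smallest arc that contains $E_*$ and is disjoint from $E_1$. As before, the measure of $E_1\times V$ does not increase. For each component $V'$ of $V\setminus E_*$, the measure of $E_1\times V'$ does not decrease, by Theorem 6.1. So the measure of $E_1\times E_*$ does not increase.

From $\xi_2$ to $\xi'$, the map is lowered away from all the $E_j$. By Theorem 6.1, the measure of each $E_1\times E_j$ strictly decreases.

For the future-convex statement, apply $\sigma$ and exchange the two immersions. ∎

### 7.2. Properness

**Proposition 7.2.** *Let $X_n\to X$, and let $P_n$ be past-convex isometric immersions with continuous boundary maps. Suppose that $\xi_n\to\pi$ on $(\zeta_1,\zeta_2)$ and $\xi_n\to2\pi$ on $(\zeta_2,\zeta_1+2\pi)$. Let $a_n$ and $c_n$ converge to interior points of these two arcs. Put $\alpha_n=\xi_n^{-1}(\pi/2)$ and $\beta_n=\xi_n^{-1}(3\pi/2)$. Then*
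$$\limsup\mathcal L_{\eta_n}\big([\alpha_n,a_n]\times[\beta_n,c_n]\big)<\log2.$$

*Proof.* We may assume that these numbers converge to some $\lambda\in[0,\infty]$, and we extract subsequences freely. Let $\gamma$ be the geodesic of $X$ with endpoints $\zeta_1,\zeta_2$.

*The left frames.* At a point outside $\gamma$, one of the two arcs has visual angle greater than $\pi$. By (3.4), a finite limit of the left frames there would be constant on an interval. So they diverge. By Lemma 4.3, $\Pi_{l,n}$ tends to the ideal point $\pi$ on one side of $\gamma$, and to $0$ on the other.

Fix $x\in\gamma$. There are then points $x_n\to x$ with $\Pi_{l,n}(x_n)$ on the geodesic joining $\pi/2$ to $3\pi/2$. By Lemma 4.3, the left frames at $x_n$ are bounded. Take $v_n\to v$ at these points, with $v^+=\zeta_1$. By (3.4), any limit of $g_{l,n}(v_n)$ fixes $0$ and $\pi$. By the position of $\Pi_{l,n}(x_n)$, it is the identity.

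*The right boundary map.* Normalize $g_{r,n}(v_n)=1$. Let $\eta(\theta)$ be a limit of $\eta_n((v_n+\theta)^+)$. From (3.4) and (3.5),
$$0\le\eta(\theta)\le\theta\ \text{ on }(0,\pi),\qquad \pi\le\eta(\theta)\le\theta\ \text{ on }(\pi,2\pi).\tag{7.1}$$
We claim that $\eta=0$ on the first interval and $\eta=\pi$ on the second.

Follow the geodesic with initial vector $w_n=v_n+\pi/2$. Suppose its right frames were bounded on a fixed interval $[0,t]$. Then $P_n^{-1}dP_n$ would be bounded there, hence so would $P_n$ and the left frames. This is false. So there are times $t_n\to0$ at which the right frames diverge.

By Lemma 4.3, $\eta$ equals a constant $c$ on a half-circle. By (7.1), either this half-circle is $(0,\pi)$ and $c\equiv0$, or it is $(\pi,2\pi)$ and $c\equiv\pi$, modulo $2\pi$. The same lemma shows that $c$ is congruent to $\lim\Phi_{r,n}((w_n)_{t_n})$. This limit lies in $[0,\pi/2]$, by (3.6) and (7.1). So the first alternative holds. The direction $v_n+3\pi/2$ gives the other half of the claim.

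*The cross-ratio.* Using (3.4) and (3.5) once more,
$$\big(\eta_n(\alpha_n),\eta_n(a_n),\eta_n(\beta_n),\eta_n(c_n)\big)\to(\alpha,0,\beta,\pi),\qquad\alpha\in[-\tfrac\pi2,0],\ \beta\in[\tfrac\pi2,\pi].$$
Hence $\lambda\le\log2$, with equality only if $\alpha=-\pi/2$ and $\beta=\pi/2$.

Suppose equality holds, and repeat the construction at another point $x'\in\gamma$. In both right normalizations the four points have the same four distinct limits. So the two normalizations differ by elements tending to $1$. Then $P_n(x_n)$ and $P_n(x_n')$ have the same limit, which contradicts Lemma 3.1(1). ∎

## 8. The proof of the main theorem

*Existence.* Take tame planes $X_n^\pm\to X^\pm$ and piecewise linear homeomorphisms $f_n\to f$. Theorem 1.1 gives realizations $P_n^\pm$ with continuous boundary maps $\xi_n,\eta_n$.

We claim that $\mathcal L_{\xi_n}(U\times V)$ is bounded away from zero, for any two disjoint, nondegenerate closed arcs $U,V$. Otherwise, along a subsequence, the geodesics spanning $\xi_n(U)$ and $\xi_n(V)$ are at distance $R_n\to\infty$. Divide their common perpendicular segment into $\lfloor\sqrt{R_n}\rfloor$ equal parts. For one of these parts, the set of $\zeta$ such that $\xi_n(\zeta)$ projects orthogonally into it has Lebesgue measure $o(1)$.

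Normalize on the left so that the midpoint of this part is $J$ and the perpendicular has endpoints $0$ and $\pi$. After extraction, $\xi_n$ converges to a step function as in Proposition 7.2. Apply that proposition to $P_n^+$ and, through $\sigma$, to $P_n^-$. For large $n$, both
$$\mathcal L_{\eta_n}([\alpha_n,a_n]\times[\beta_n,c_n])\quad\text{and}\quad\mathcal L_{\eta_n}([a_n,\beta_n]\times[c_n,\alpha_n+2\pi])$$
are less than $\log2$. This contradicts (2.1) and proves the claim.

By the claim and (2.1), the cross-ratio of the image under $\xi_n$ of a fixed quadruple does not degenerate. Normalize $\xi_n$ at three points. By Helly's theorem, a subsequence converges to a strictly increasing map.

By Proposition 4.4, right translates of $P_n^+$ and of $P_n^-$ converge. Both limiting right boundary maps are strictly increasing, so by Section 2.2 the same translations can be used on both sides. The limits $P^\pm$ satisfy $\partial P^+=\partial P^-\circ f$ outside a countable set. Their ideal boundaries agree, because the $1$-Lipschitz graphs converge uniformly on the closed hemisphere.

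*Uniqueness.* Consider two realizations, with boundary maps $(\xi,\eta)$ and $(\xi',\eta')$. If $\xi'=A\xi$ for some $A\in G$, then Proposition 4.2(1) gives $P'^\pm=AP^\pm A_\pm^{-1}$. Since $A_+\eta=\eta'=A_-\eta$, we have $A_+=A_-$, and the realizations are congruent.

Suppose instead that no such $A$ exists. Then the images under $\xi$ and $\xi'$ of some four continuity points have different cross-ratios. Match three of them by a left translation, and perturb this translation slightly. We may thus assume that $\xi'-\xi$ has strictly alternating signs at the four points.

The periodic function $\xi'-\xi$ has bounded variation. By the coarea formula, for almost every $t$ the set $\{\xi'-\xi>t\}$ is, up to a null set, a finite union of arcs. Choose such a small $t$ which is not a one-sided limit of $\xi'-\xi$ at any jump of $\eta$ or $\eta'$. Replace $\xi$ by $k_t\xi$. We obtain arcs with endpoints $a_j<b_j$, $1\le j\le k$, with $k\ge2$, satisfying the hypotheses of Proposition 7.1.

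If $\eta'$ jumped at $a_j$, then $\xi'-\xi$ would jump there from a negative to a positive value. So $\xi'$ would jump too, contrary to Lemma 3.2. Hence $\eta'$ is continuous at every $a_j$. In the same way, $\eta$ is continuous at every $b_j$.

Let $\mathcal E^+$, $\mathcal E^-$ and $\mathcal E^\circ$ denote the set $E_1\times E_*$ formed with the arcs $(a_j,b_j]$, $[a_j,b_j)$ and $(a_j,b_j)$ respectively. Proposition 7.1, applied to $X^+$, gives
$$\mathcal L_{\eta'}(\mathcal E^\circ)\le\mathcal L_{\eta'}(\mathcal E^+)<\mathcal L_\eta(\mathcal E^+)=\mathcal L_\eta(\mathcal E^\circ).$$
Applied to $X^-$, it gives
$$\mathcal L_\eta(\mathcal E^\circ)\le\mathcal L_\eta(\mathcal E^-)<\mathcal L_{\eta'}(\mathcal E^-)=\mathcal L_{\eta'}(\mathcal E^\circ).$$
This contradiction proves Theorem A. ∎

*Proof of Corollary 1.4.* For (1), precomposition by a group element gives another realization, and uniqueness applies.

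For (2), let $(P^+,P^-)$ realize $(X,X,\mathrm{id})$. Then $(\tau P^-,\tau P^+)$ is a realization with the two boundary maps exchanged. So $\eta=A\xi$ for some $A\in G$. By Lemma 3.2 both maps are continuous. The ideal boundary is therefore the graph of $A$, which bounds a spacelike plane. Conversely, a past-convex embedding $P$ with such a boundary can be normalized so that $\xi=\eta$. Then $(P,\tau P)$ realizes $(X,X,\mathrm{id})$, and uniqueness follows from Theorem A. ∎
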